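\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exm}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\makeatletter\@addtoreset{equation}{section}\makeatother
\newcommand{\Hh}{\mathcal H}\newcommand{\Kk}{\mathcal K}\newcommand{\Ee}{\mathcal E}
\newcommand{\Ll}{\mathcal L}\newcommand{\Pp}{\mathcal P}\newcommand{\Bb}{\mathcal B}
\newcommand{\Mm}{\mathcal M}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}\newcommand{\fN}{\mathfrak N}
\newcommand{\CC}{\mathbb C}\newcommand{\eps}{\varepsilon}\newcommand{\dg}{\preccurlyeq}

\begin{document}

\title{Norm limits of commuting nilpotent operators}
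\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every commuting $n$-tuple of quasinilpotent Hilbert space operators is shown to be a norm limit of commuting $n$-tuples of nilpotent operators. This solves Halmos's seventh problem in several variables. On a separable space we also determine the quasinilpotent tuples whose similarity orbit has all nilpotent tuples in its closure, and we approximate tuples with totally disconnected spectrum by commuting algebraic ones.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Hh$ be a Hilbert space. The invertible operators on $\Hh$ act by simultaneous similarity on the $n$-tuples of commuting bounded operators, and the nilpotent tuples form an invariant set. For $n=1$ and separable $\Hh$ the norm closure of this set is well understood. Answering the seventh problem of Halmos \cite{halmos}, Apostol and Voiculescu \cite{av} showed that it contains every quasinilpotent operator. Herrero \cite{normal} found its normal members, and Apostol, Foia\c{s} and Voiculescu \cite{afv} described it completely. Apostol \cite{apostol}, following Herrero \cite{universal}, proved that it is the closure of the orbit of any quasinilpotent operator without compact powers. See \cite{book} for this theory and \cite{skoufranis,im} for later work in operator algebras.

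The closest earlier work on tuples is that of Curto and Herrero \cite{ch}. They built a Rota model for the Taylor spectrum and studied quasinilpotent tuples, tuples with totally disconnected spectrum, and limits of nilpotent and of normal tuples. The one-variable approximation arguments, however, alter entries of operator matrices. When applied to each coordinate in turn they give operators that only almost commute. To our knowledge the following problem has remained open for every $n\geq2$:
\begin{quote}
\textit{Is every commuting $n$-tuple of quasinilpotent operators a norm limit of commuting $n$-tuples of nilpotent operators?}
\end{quote}
We answer it affirmatively for all $n$ and for Hilbert spaces of any dimension. In fact, on an infinite-dimensional space any commuting tuple can be made nilpotent, and kept commuting, by moving each coordinate by little more than twice its spectral radius (Theorem~\ref{main}).

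Our starting point is the way Niemiec \cite{niemiec} reaches the closure of a two-sided orbit. He cuts the space along a subspace on which the operator is under control, matches the pieces by their dimensions, and suppresses the remainder by an invertible operator that rescales one piece. Such a move stays inside an orbit, so in our setting it preserves commutativity exactly. We make it along invariant subspaces, where it is classical (Lemma~\ref{rescale}), and along almost invariant ones (Theorem~\ref{orbit}). We combine it with Rota's model \cite{rota}, in a two-sided form of the kind used in \cite{book}. The new point is that, after an ampliation, both the similarities and the nilpotent approximants can be taken to be operator matrices with entries in a prescribed commutative algebra (Proposition~\ref{one}). Each coordinate is then treated on its own tensor factor, and the results commute.

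The applications concern separable spaces. They are a several-variable form of Apostol's theorem (Theorem~\ref{orbit}), an analogue of the Motzkin--Taussky theorem valid for every $n$ (Theorem~\ref{disc}), and the Apostol--Foia\c{s}--Voiculescu criterion for commuting sums of normal and quasinilpotent tuples (Theorem~\ref{spectral}). We do not obtain a spectral description of all limits of nilpotent tuples for $n\geq2$.

\textbf{Notation.} Hilbert spaces are complex and $n\geq1$ is fixed. A \emph{tuple} is always an $n$-tuple $T=(T_1,\dots,T_n)$ of pairwise commuting bounded operators. We put $\|T\|=\max_j\|T_j\|$, and all limits are norm limits. A tuple is nilpotent, quasinilpotent, algebraic or normal if each of its coordinates is. Direct sums, ampliations $T\otimes I$ and similarities are taken coordinatewise. Similar tuples may act on different spaces, and $\cong$ denotes unitary equivalence. We write $O$ for the zero tuple on $\ell^2$, $\sigma(T)$ for the Taylor spectrum, and $r(X)$ for the spectral radius of an operator $X$. The rank of an operator is the Hilbert dimension of the closure of its range. For a multi-index $\alpha$ we put $T^\alpha=T_1^{\alpha_1}\cdots T_n^{\alpha_n}$.

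\section{Degenerations}

This section contains two elementary facts on orbits and the two known theorems needed for the main result.

\begin{Def}
We write $X\dg Y$ if the tuple $X$ is a limit of tuples similar to $Y$. By $\fN$ we denote the class of all limits of nilpotent tuples.
\end{Def}

The relation $\dg$ is transitive and is preserved by finite direct sums and by ampliations. The class $\fN$ is closed under limits and finite direct sums, and $X\dg Y\in\fN$ implies $X\in\fN$.

\begin{Lem}\label{rescale}
Let $V$ be a closed invariant subspace of a tuple $T$. If $T'$ is the restriction of $T$ to $V$ and $T''$ is its compression to $V^\perp$, then $T'\oplus T''\dg T$.
\end{Lem}
\begin{proof}
Conjugation by $tI_V\oplus I_{V^\perp}$ multiplies the only off-diagonal block of each $T_j$ by $t$. Let $t\to0$.
\end{proof}

\begin{Lem}[Rota]\label{rota}
A quasinilpotent tuple $Q$ is similar to tuples of arbitrarily small norm.
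\end{Lem}
\begin{proof}
For $\eps>0$ the operator $G=(\sum_\alpha\eps^{-2|\alpha|}(Q^\alpha)^*Q^\alpha)^{1/2}$ is bounded and invertible, and $\|GQ_jx\|\leq\eps\|Gx\|$ for all $x$.
\end{proof}

\begin{Thm}[Voiculescu \cite{voiculescu}, Hadwin \cite{hadwin}]\label{vh}
Let $\pi,\pi'$ be unital representations of a separable unital $C^*$-algebra. If $\pi(a)$ and $\pi'(a)$ have the same rank for every $a$, there are unitaries $W_k$ with $W_k\pi'(a)W_k^*\to\pi(a)$ for every $a$.
\end{Thm}

For infinite-dimensional $\Hh$, let $J$ be the closure of the ideal of operators of rank less than $\dim\Hh$. It is a proper ideal of $\Bb(\Hh)$, and for separable $\Hh$ it consists of the compact operators. Given a separable $C^*$-algebra $\fA\subset\Bb(\Hh)$ containing $I$, we fix a unital representation $\rho$ of $\fA$ with kernel $\fA\cap J$ on a nonzero separable space.

\begin{Cor}\label{absorb}
Every tuple $T$ with coordinates in $\fA$ is a limit of tuples unitarily equivalent to $T\oplus(\rho(T)\otimes I_\Hh)$.
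\end{Cor}
\begin{proof}
If $\rho(a)\neq0$, then $a$ has rank $\dim\Hh$. Hence $a$ and $a\oplus(\rho(a)\otimes I_\Hh)$ have the same rank for all $a\in\fA$.
\end{proof}

\begin{Thm}[Herrero \cite{normal}]\label{herrero}
A normal operator on a separable Hilbert space whose spectrum is connected and contains $0$ is a limit of nilpotent operators.
\end{Thm}

\section{Nilpotent approximants}

Let $\fB$ be a commutative unital closed subalgebra of $\Bb(\Ee)$. For Hilbert spaces $\Kk,\Kk'$, let $\fB[\Kk,\Kk']$ be the closed linear span of the operators $b\otimes X$ with $b\in\fB$ and $X\in\Bb(\Kk,\Kk')$. Put $\fB[\Kk]=\fB[\Kk,\Kk]$. These classes are closed under composition. We call a member of $\fB[\Kk,\Kk']$ \emph{$\fB$-invertible} if it has a two-sided inverse in $\fB[\Kk',\Kk]$.

Let $U$ be multiplication by $z$ on $\Ll=L^2(\mathbb T)$. Let $P_+$ be the projection onto the Hardy space $H^2$, and put
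\[
P_-=I-P_+,\qquad U_0=P_+UP_++P_-UP_-.
\]

The next lemma and the proposition after it carry the argument.

\begin{Lem}\label{shift}
Let $y\in\fB[\Kk]$ and $r(y)<1$. There are $\fB$-invertible elements $g_t\in\fB[(\Kk\otimes\Ll)\oplus\Kk,\Kk\otimes\Ll]$, $t>0$, such that
\[
g_t\bigl((I\otimes U)\oplus y\bigr)g_t^{-1}\to I\otimes U_0\qquad(t\to0).
\]
\end{Lem}
\begin{proof}
Regard $\Ee\otimes\Kk\otimes\Ll$ as the space of square-integrable functions $h=\sum_kh_kz^k$ with values in $\Ee\otimes\Kk$. Put $h_\pm=(I\otimes P_\pm)h$ and $h_+(y)=\sum_{k\geq0}y^kh_k$. Multiplication by $z-y$ is invertible, with inverse $\sum_{k\geq0}z^{-k-1}y^k$. For $h=h_+$ we have
\begin{equation}\label{div}
((z-y)h)(y)=0,\qquad\bigl[(z-y)^{-1}(h-h(y))\bigr]_-=0.
\end{equation}
Indeed, both formulas are clear for monomials and extend by continuity. Define
\[
\Lambda h=\bigl(h_++(z-y)h_-,\ h_+(y)\bigr),\qquad
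\Xi(f,v)=\bigl(f-(z-y)q\bigr)+q,
\]
where $q=[(z-y)^{-1}(f-v)]_-$ and $v$ is viewed as a constant function.

The function
\[
f-(z-y)q=v+(z-y)\bigl[(z-y)^{-1}(f-v)\bigr]_+
\]
has no negative Fourier coefficients, and by \eqref{div} its value at $y$ is $v$. Thus $\Lambda\Xi=I$. If $(f,v)=\Lambda h$, then \eqref{div} gives $q=h_-$, so $\Xi\Lambda=I$. Since $\sum_k\|y^k\|<\infty$, the series defining $\Lambda$ and $\Xi$ converge in operator norm. Hence $\Xi$ is $\fB$-invertible.

We have $(I\otimes U_0)h=zh_++(zh_--h_{-1})$, where the last bracket has only negative Fourier coefficients. Therefore, by \eqref{div},
\[
\bigl((I\otimes U)\oplus y\bigr)\Lambda h-\Lambda(I\otimes U_0)h
=\bigl((z-y)h_{-1},0\bigr)=\Lambda\bigl((z-y)h_{-1}\bigr).
\]
This means that $\Xi((I\otimes U)\oplus y)\Xi^{-1}=I\otimes U_0+X$, where $Xh=(z-y)h_{-1}$. As $X=(I\otimes P_+)X(I\otimes P_-)$, we may rescale as in Lemma~\ref{rescale}. The operator $g_t=(I\otimes(tP_++P_-))\Xi$ conjugates $(I\otimes U)\oplus y$ to $I\otimes U_0+tX$.
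\end{proof}

From now on $P$ is a diagonal operator on a separable space $\Kk_*$ whose eigenvalues are the rational numbers in $[0,4]$, each with infinite multiplicity. We put
\[
\Kk=\Kk_*\otimes\Ll,\qquad\Kk_0=\ker P\otimes\Ll,\qquad\Kk_1=\ker(P-I)\otimes\Ll.
\]

\begin{Pro}\label{one}
There is a contraction $Z$ on $\Kk$ with the following property. For every $\fB$, all $b,c\in\fB$ and every $R>r(b)+r(c)$ there is $m\in\fB[\Kk]$ such that:
\begin{enumerate}[\upshape(a)]
\item $m$ is a limit of nilpotent elements of $\fB[\Kk]$;
\item the subspaces $\Ee\otimes\Kk_0$ and $\Ee\otimes\Kk_1$ reduce $m$, which acts on them as $0$ and as $c\otimes I$, respectively;
\item there are $\fB$-invertible $g_t\in\fB[\Kk]$ with $g_tmg_t^{-1}\to b\otimes I+R\,I\otimes Z$ as $t\to0$.
\end{enumerate}
\end{Pro}
\begin{proof}
Let $(\varphi,\chi,\psi)\colon[0,4]\to[0,1]^3$ be the path which is affine between consecutive integers and at $0,1,2,3,4$ takes the values
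\[
(0,0,0),\quad(0,0,1),\quad(0,0,0),\quad(1,0,0),\quad(1,1,0).
\]
On $\Ee\otimes\Kk_*\otimes\Ll$ put
\begin{equation}\label{m}
m=b\otimes\varphi(P)\otimes I+R\,I\otimes\chi(P)\otimes U+c\otimes\psi(P)\otimes I.
\end{equation}
Point (b) is clear.

(a): Approximate $\varphi,\chi,\psi$ uniformly by polynomials vanishing at $0$. Then use Theorem~\ref{herrero} to approximate $P$ by a nilpotent operator $W$. These substitutions in \eqref{m} give an element of $\fB[\Kk]$ as close to $m$ as we wish. It is the product of $I\otimes W\otimes I$ and an operator commuting with it, so it is nilpotent.

(c): Let $\Kk',\Kk'',\Kk'''$ be the spectral subspaces of $P$ for $[0,3]$, $(3,4)$ and $\{4\}$. In the corresponding decomposition,
\[
m-b\otimes I=y\ \oplus\ R\bigl(I\otimes\chi(P)|_{\Kk''}\otimes U\bigr)\ \oplus\ R\bigl(I\otimes I_{\Kk'''}\otimes U\bigr),
\]
where
\[
y=b\otimes(\varphi(P)-I)|_{\Kk'}\otimes I+c\otimes\psi(P)|_{\Kk'}\otimes I\in\fB[\Kk'\otimes\Ll].
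\]
The two terms of $y$ commute, so $r(y)\leq r(b)+r(c)<R$.

Both $\Kk'''$ and $\Kk'\otimes\Ll$ have dimension $\aleph_0$, and we identify them. Lemma~\ref{shift}, applied to $y/R$, gives $\fB$-invertible operators which conjugate the sum of the first and third summands to operators tending to $R\,I\otimes U_0$. Extend them by the identity on the second summand. After a fixed unitary identification of the target space with $\Kk$, we obtain $\fB$-invertible $g_t\in\fB[\Kk]$ such that
\[
g_t(m-b\otimes I)g_t^{-1}\to R\,I\otimes Z,\qquad
Z\cong(I\otimes U_0)\oplus(\chi(P)|_{\Kk''}\otimes U).
\]
The contraction $Z$ does not depend on $\fB,b,c$ or $R$. Finally, $b\otimes I$ commutes with $g_t$ because $\fB$ is commutative.
\end{proof}

Let $Z^{(j)}$ denote $Z$ acting on the $j$th factor of $\Kk^{\otimes n}$. For a tuple $B$ on $\Hh_B$, a Hilbert space $\Hh_C$ and positive numbers $R=(R_1,\dots,R_n)$, consider on $\Hh_B\otimes\Hh_C\otimes\Kk^{\otimes n}$ the tuple
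\[
B[R]=\bigl(B_j\otimes I\otimes I+R_j\,I\otimes I\otimes Z^{(j)}\bigr)_{j=1}^n.
\]
Its $j$th coordinate differs from an ampliation of $B_j$ by at most $R_j$.

\begin{Pro}\label{many}
Let $B$ and $C$ be tuples on nonzero spaces $\Hh_B$ and $\Hh_C$, and let $R_j>r(B_j)+r(C_j)$ for all $j$. Then $B[R]\dg M$ for some $M\in\fN$ which has $(C\otimes I_{\ell^2})\oplus O$ as an orthogonal direct summand.
\end{Pro}
\begin{proof}
Let $\Ee=\Hh_B\otimes\Hh_C$, and let $\fB$ be the closed unital algebra generated by the commuting operators $b_j=B_j\otimes I$ and $c_j=I\otimes C_j$. For $x\in\fB[\Kk]$, let $x^{(j)}$ be the operator on $\Ee\otimes\Kk^{\otimes n}$ which acts as $x$ on $\Ee$ and the $j$th copy of $\Kk$, and as the identity on the other copies. The map $x\mapsto x^{(j)}$ is an isometric homomorphism. Moreover,
\begin{equation}\label{legs}
x^{(j)}w^{(k)}=w^{(k)}x^{(j)}\qquad(x,w\in\fB[\Kk],\ j\neq k).
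\end{equation}
This holds for elementary tensors since $\fB$ is commutative, and in general by continuity.

Let $m_j$ and $g_{j,t}$ be given by Proposition~\ref{one} for $b_j,c_j,R_j$. Put
\[
M=\bigl(m_1^{(1)},\dots,m_n^{(n)}\bigr),\qquad G_t=g_{1,t}^{(1)}\cdots g_{n,t}^{(n)}.
\]
By \eqref{legs}, $M$ is a tuple. By \eqref{legs} again, the nilpotent approximants from (a) for different $j$ commute with one another, so $M\in\fN$. For the same reason
\[
G_tM_jG_t^{-1}=(g_{j,t}m_jg_{j,t}^{-1})^{(j)},
\]
and (c) gives $G_tMG_t^{-1}\to B[R]$. By (b), the orthogonal subspaces $\Ee\otimes\Kk_1^{\otimes n}$ and $\Ee\otimes\Kk_0^{\otimes n}$ reduce $M$. On the first one $M$ is an infinite ampliation of $C$, and on the second it is zero.
\end{proof}

\begin{Pro}\label{near}
Let $T$ be a tuple on an infinite-dimensional space $\Hh$, and let $C$ be a tuple on a (possibly zero) space of dimension at most $\dim\Hh$. Suppose that $R_j>r(T_j)+r(T_j\oplus C_j)$ for all $j$. Then there are a tuple $T'$ on $\Hh$ and a tuple $M\in\fN$ on a space of dimension $\dim\Hh$ such that
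\[
\|T_j-T_j'\|<R_j\quad(j=1,\dots,n),\qquad T'\dg M\oplus C\oplus O.
\]
\end{Pro}
\begin{proof}
Choose $R_j'<R_j$ which still satisfy the hypothesis. Let $\fA$ be generated by $I$ and the coordinates of $T$, and put $B=\rho(T)$. Then $r(B_j)\leq r(T_j)$. Apply Proposition~\ref{many} to $B$, $T\oplus C$ and $R'$. The resulting tuple $M$ acts on a space of dimension $\dim\Hh$ and contains $T$, $C$ and $O$ as summands with infinite multiplicity. Hence
\[
T\oplus B[R']\dg T\oplus M\cong M\cong M\oplus C\oplus O.
\]
The $j$th coordinate of $T\oplus B[R']$ is within $R_j'$ of that of a tuple unitarily equivalent to $T\oplus(B\otimes I_\Hh)$. By Corollary~\ref{absorb}, a suitable unitary copy of $T\oplus B[R']$ serves as $T'$.
\end{proof}

We can now prove the main result.

\begin{Thm}\label{main}
Let $T$ be a commuting $n$-tuple on an infinite-dimensional Hilbert space, and let $\eps>0$. There is a commuting $n$-tuple $N$ of nilpotent operators with
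\[
\|T_j-N_j\|<2r(T_j)+\eps\qquad(j=1,\dots,n).
\]
\end{Thm}
\begin{proof}
Use Proposition~\ref{near} with $C$ acting on the zero space and with $R_j=2r(T_j)+\eps$. Since $T'\dg M\oplus O\in\fN$, the tuple $T'$ is a limit of nilpotent tuples.
\end{proof}

Quasinilpotent matrices are nilpotent, so no restriction on the dimension is needed in the following.

\begin{Cor}\label{halmos}
On any Hilbert space, every commuting $n$-tuple of quasinilpotent operators is a norm limit of commuting $n$-tuples of nilpotent operators.
\end{Cor}

\begin{Rem}
The factor $2$ in Theorem~\ref{main} cannot be replaced by a number less than $1$, because $\|I-X\|\geq1$ for nilpotent $X$. For tuples $B\otimes I_{\ell^2}$ the factor $1$ works, by Proposition~\ref{many} with $C=O$. We do not know the best factor in general.
\end{Rem}

\section{Application: closures of similarity orbits}

In the rest of the paper $\Hh$ is separable and infinite-dimensional. Let $S$ be the tuple of multiplications by the coordinates on $H^2(\mathbb D^n)$. The space $\Pp_m$ of polynomials of total degree less than $m$ is invariant for $S^*=(S_1^*,\dots,S_n^*)$. Denote the restriction by $F^{(m)}$, and put
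\[
\Phi_m=(F^{(m)}\otimes I_{\ell^2})\oplus O.
\]

\begin{Lem}\label{models}
Every tuple $T\in\fN$ on $\Hh$ is a limit of tuples each of which is similar to some $\Phi_m$.
\end{Lem}
\begin{proof}
We may assume that $T$ is nilpotent. By Proposition~\ref{near} with small $R_j$, it is a limit of tuples similar to $N\oplus O$, where $N$ ranges over the nilpotent tuples on $\Hh$. Fix such an $N$, and choose $m$ with $N^\alpha=0$ for $|\alpha|\geq m$. The map
\[
h\mapsto\sum_{|\alpha|<m}z^\alpha\otimes N^\alpha h
\]
is bounded below and intertwines $N$ with $F^{(m)}\otimes I_\Hh$. By Lemma~\ref{rescale}, $N\oplus N''\dg F^{(m)}\otimes I_\Hh$ for some nilpotent $N''$. Lemma~\ref{rota} allows us to replace $N''$ by a zero tuple. Thus $N\oplus O\dg\Phi_m$.
\end{proof}

If $Q$ is quasinilpotent and $f=\sum f_\alpha w^\alpha$ is a power series convergent near $0\in\CC^n$, then $f(Q)=\sum f_\alpha Q^\alpha$ converges in norm.

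\begin{Thm}\label{orbit}
For a quasinilpotent tuple $Q$ on $\Hh$ the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item the similarity orbit of $Q$ has the same closure as the set of all nilpotent tuples on $\Hh$;
\item $f(Q)$ is noncompact for every nonzero convergent power series $f$.
\end{enumerate}
\end{Thm}
\begin{proof}
(a)$\Rightarrow$(b): Suppose that $f(Q)$ is compact and $f_\alpha\neq0$. Take $m>|\alpha|$. By (a), $\Phi_m$ is a limit of tuples $Q^{(k)}$ similar to $Q$. Cauchy's formula over a small torus shows that $f(Q^{(k)})\to f(\Phi_m)$, so $f(\Phi_m)$ is compact. But $\langle f(F^{(m)})z^\alpha,1\rangle=f_\alpha\neq0$, and $F^{(m)}$ occurs in $\Phi_m$ with infinite multiplicity. This is a contradiction.

(b)$\Rightarrow$(a): By Corollary~\ref{halmos} and Lemma~\ref{models}, it suffices to prove that $\Phi_m\dg Q$ for every $m$. Fix $m$ and write $F=F^{(m)}$ and $\Pp=\Pp_m$. Let $\fA$ be generated by $I$ and the coordinates of $Q$, and put $B=\rho(Q)$ and $D=B\otimes I_{\ell^2}$. We shall show that
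\begin{equation}\label{goal}
F\oplus O\dg D.
\end{equation}
Ampliating \eqref{goal} gives $\Phi_m\dg D$. Lemma~\ref{rota} and Corollary~\ref{absorb} then yield $\Phi_m\cong O\oplus\Phi_m\dg Q\oplus D\dg Q$, as required.

Fix $0<\eps<1$. Let $(e_k)$ be an orthonormal basis of the space of $B$, let $(\delta_k)$ be one of $\ell^2$, and put $\xi=\sum_k2^{-k}e_k\otimes\delta_k$. Since $D$ is quasinilpotent,
\[
\Gamma x=\sum_\alpha\eps^{-|\alpha|}\langle D^\alpha x,\xi\rangle z^\alpha
\]
defines a bounded operator into $H^2(\mathbb D^n)$. It satisfies $\Gamma D_j=\eps S_j^*\Gamma$.

The range of $\Gamma$ is dense. Indeed, let $\sum g_\alpha z^\alpha$ be orthogonal to it, and put $f=\sum\bar g_\alpha\eps^{-|\alpha|}w^\alpha$. This series converges near $0$, and $f(D)^*\xi=0$. By the choice of $\xi$ we get $\rho(f(Q))=f(B)=0$. So $f(Q)$ is compact, and (b) gives $f=0$.

Choose an invertible $G$ with $\|GDG^{-1}\|\leq\eps$, and put $A=GDG^{-1}\oplus\eps S^*$. Then $\|A\|\leq\eps$. For $t>0$ the operator $J_tx=(tGx,\Gamma x)$ is bounded below and intertwines $D$ with $A$. Its range $\Mm_t$ is therefore closed and invariant for $A$, and $A|_{\Mm_t}$ is similar to $D$.

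Let $\iota p=(0,p)$ for $p\in\Pp$, so that $A_j\iota=\eps\iota F_j$. Since $\Pp$ is finite-dimensional and $\Gamma$ has dense range, there is a linear map $V$ on $\Pp$ with $\Gamma V$ as close to the inclusion of $\Pp$ as we wish. For small $t$ the map $J_tV$ is then close to $\iota$, and so is the isometry $W\colon\Pp\to\Mm_t$ from its polar decomposition. We may thus assume that $\|A_jW-\eps WF_j\|\leq\eps^m$ for all $j$.

Cut $\Mm_t$ along $W\Pp$ and identify the complement with $\ell^2$. This shows that $D$ is similar to a tuple with coordinates
\[
\begin{pmatrix}\eps F_j+E_j&X_j\\E_j'&Y_j\end{pmatrix},\qquad
\|E_j\|,\|E_j'\|\leq\eps^m,\quad\|X_j\|,\|Y_j\|\leq\eps.
\]
Now rescale the first piece by $Lz^\alpha=\eps^{|\alpha|}z^\alpha$. We have $\|L\|=1$, $\|L^{-1}\|=\eps^{1-m}$ and $L(\eps F_j)L^{-1}=F_j$. After conjugation by $L\oplus I$, each of the four blocks is within $\eps$ of the corresponding block of $F_j\oplus0$. As $\eps$ was arbitrary, \eqref{goal} follows.
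\end{proof}

\begin{Exm}
Let $y$ be the weighted shift $y\delta_k=2^{-k}\delta_{k+1}$, and let $Q_j$ act as $y$ on the $j$th factor of $(\ell^2)^{\otimes(n+1)}$. Then $Q$ satisfies (b). Hence the limits of nilpotent tuples on $\Hh$ form the closure of a single orbit. For $n=1$ condition (b) says that no power of $Q$ is compact, as in \cite{apostol}. For $n\geq2$ it is not enough to test polynomials: no nonzero polynomial in the pair $(y,e^y-I)\otimes I_{\ell^2}$ is compact, yet the pair fails (b).
\end{Exm}

\section{Diagonalizable approximants}

Call a tuple \emph{diagonalizable} if it is similar to a normal tuple with finite spectrum. Commuting pairs of matrices are limits of diagonalizable pairs \cite{mt}, but this fails for longer tuples in general \cite{gerstenhaber}. The next lemma shows that for nilpotent tuples the obstruction disappears in infinite dimension. The deformation in its proof is the usual smoothing of a monomial ideal; compare \cite{hartshorne}.

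\begin{Lem}\label{diag}
Let $\delta>0$. Every tuple $T\in\fN$ on $\Hh$ is a limit of tuples similar to normal tuples which have finite spectrum and norm at most $\delta$.
\end{Lem}
\begin{proof}
By Lemma~\ref{models} it is enough to treat $\Phi_m$. Define $\Delta_j$ on $\Pp_m$ by $\Delta_jz^\alpha=\alpha_jz^\alpha$. The operator $F_j^{(m)}+t\Delta_j$ acts on the $j$th variable only, so these operators commute. They are triangular in the monomials ordered by degree. For $t>0$ their joint eigenvalues $t\alpha$, $|\alpha|<m$, are distinct, so $F^{(m)}+t\Delta$ is similar to $t\Delta$. Ampliate, add $O$, and let $t\to0$.
\end{proof}

We use two results of Taylor \cite{taylor1,taylor2}. The $j$th coordinate projection of $\sigma(T)$ is $\sigma(T_j)$. If $\sigma(T)$ is a disjoint union of finitely many nonempty compact sets $\sigma_k$, there are idempotents $p_k$ commuting with $T$, with sum $I$ and $p_kp_l=0$ for $k\neq l$, such that the restriction of $T$ to the range of $p_k$ has spectrum $\sigma_k$. An isolated point of $\sigma(T)$ has \emph{finite multiplicity} if its idempotent has finite rank.

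\begin{Thm}\label{disc}
A tuple $T$ on $\Hh$ with totally disconnected Taylor spectrum is a limit of algebraic tuples. If, in addition, $\sigma(T)$ has no isolated point of finite multiplicity, then $T$ is a limit of diagonalizable tuples.
\end{Thm}
\begin{proof}
Fix $\eps>0$. Split $\sigma(T)$ into finitely many disjoint nonempty compact sets $\sigma_k$, each contained in a polydisc with some centre $\lambda^k$ and radius $\eps$. Let $\fA$ be generated by the coordinates of $T$ and the idempotents $p_k$, and put $B=\rho(T)$. Let $T^{[k]}$ and $B^{[k]}$ be the restrictions of $T$ and $B$ to the ranges of $p_k$ and $\rho(p_k)$. Whenever $\rho(p_k)\neq0$,
\[
r(B_j^{[k]}-\lambda_j^k)=r\bigl(\rho((T_j-\lambda_j^k)p_k)\bigr)\leq r(T_j^{[k]}-\lambda_j^k)\leq\eps.
\]
Form $B[R]$ with $\Hh_C=\ell^2$ and $R_j=3\eps$. By Corollary~\ref{absorb}, $T$ is within $4\eps$ of a unitary copy of $T\oplus B[R]$. The latter tuple is similar to
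\[
\bigoplus_k\bigl(T^{[k]}\oplus B^{[k]}[R]\bigr).
\]

If $p_k$ has finite rank, then $\rho(p_k)=0$. The $k$th summand then acts on a finite-dimensional space and is algebraic. This case does not occur under the additional hypothesis. If $p_k$ has infinite rank, then $\rho(p_k)\neq0$, and we apply Proposition~\ref{many} to $B^{[k]}-\lambda^k$ and $C=T^{[k]}-\lambda^k$. It shows that the $k$th summand, translated by $-\lambda^k$, belongs to $\fN$. By Lemma~\ref{diag} this summand is a limit of diagonalizable tuples. Letting $\eps\to0$ proves both assertions.
\end{proof}

\begin{Rem}
The additional hypothesis cannot be dropped. Let $n=4$, let $E=(E_{13},E_{14},E_{23},E_{24})$ consist of matrix units on $\CC^4$, and let $T=E\oplus(I,I,I,I)$. Any tuple close to $T$ has a four-dimensional spectral subspace on which it is close to $E$. There it generates a unital algebra of dimension at least five, so it is not diagonalizable.
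\end{Rem}

\section{Spectral tuples}

Our last result contains both Corollary~\ref{halmos} (for separable spaces) and the normal case, which for $n=1$ is Herrero's theorem. For the necessity we use the continuity of Taylor's functional calculus, which follows from the integral formula of \cite{vasilescu}: if tuples $T^{(k)}$ converge to $T$ and $f$ is holomorphic near $\sigma(T)$, then $f(T^{(k)})$ is defined for large $k$ and converges to $f(T)$.

\begin{Thm}\label{spectral}
Let $T=D+Q$, where $D$ is a normal tuple on $\Hh$ and $Q$ is a quasinilpotent tuple whose coordinates commute with those of $D$. Then $T\in\fN$ if and only if $\sigma(D)$ is connected and contains $0$.
\end{Thm}
\begin{proof}
By Fuglede's theorem, the spectral projections of $D$ commute with the operators $Q_j$ and $Q_j^*$.

Suppose that $T\in\fN$. The similarity in the proof of Lemma~\ref{rota} commutes with $D$, so $D\dg T$ and $D\in\fN$. If the stated condition fails, there is a locally constant function $f$ on a neighbourhood of $\sigma(D)\cup\{0\}$ which vanishes near $0$ but not on all of $\sigma(D)$. Then $f(D)\neq0$, whereas $f(N)=0$ for every nilpotent tuple $N$. This contradicts the continuity of the calculus.

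Conversely, let $\sigma(D)$ be connected and contain $0$. By Corollary~\ref{halmos} we may assume that it is not a single point, so it has no isolated points. Fix $\eps>0$ and give $\CC^n$ the maximum norm. Take a maximal $\eps$-separated set $\{\lambda^k\}\subset\sigma(D)$. Partition $\sigma(D)$ into Borel sets $\sigma_k$ such that $\sigma_k$ lies within $\eps$ of $\lambda^k$ and contains a relative neighbourhood of $\lambda^k$. The corresponding spectral subspaces of $D$ are infinite-dimensional and reduce $Q$. Let $Q^{[k]}$ be the restrictions of $Q$ to them.

Let $C$ be a normal tuple on a separable space with spectrum $\eps\overline{\mathbb D}{}^n$. Apply Proposition~\ref{near} to $Q^{[k]}$ and $C$ with $R_j=2\eps$, and then apply Lemma~\ref{diag} to $M\oplus O$. We obtain a tuple $\tilde Q^{[k]}$ within $2\eps$ of $Q^{[k]}$ which is a limit of tuples similar to normal tuples with spectrum $\eps\overline{\mathbb D}{}^n$. Thus
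\[
T'=\bigoplus_k(\lambda^k+\tilde Q^{[k]})
\]
is within $3\eps$ of $T$, and it is a limit of tuples similar to normal tuples with spectrum
\[
Y=\bigcup_k(\lambda^k+\eps\overline{\mathbb D}{}^n).
\]

It remains to see that every normal tuple on $\Hh$ with spectrum $Y$ lies in $\fN$. The set $Y$ contains $\sigma(D)$ and is a connected finite union of closed polydiscs. Hence there is a continuous surjection $\gamma\colon[0,4]\to Y$ with $\gamma(0)=0$. Approximating $\gamma$ by polynomials vanishing at $0$, and then $P$ by nilpotent operators, shows that $\gamma(P)\in\fN$. Since $Y$ has no isolated points, a faithful representation of $C(Y)$ on a separable space sends every nonzero function to an operator of rank $\aleph_0$. By Theorem~\ref{vh}, every normal tuple on $\Hh$ with spectrum $Y$ is therefore a limit of unitary copies of $\gamma(P)$. So $T'\in\fN$, and letting $\eps\to0$ gives $T\in\fN$.
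\end{proof}

\begin{thebibliography}{99}
\bibitem{apostol} C. Apostol, \textit{Universal quasinilpotent operators}, Rev. Roumaine Math. Pures Appl. \textbf{25} (1980), 135--138.
\bibitem{afv} C. Apostol, C. Foia\c{s} and D. Voiculescu, \textit{On the norm-closure of nilpotents. II}, Rev. Roumaine Math. Pures Appl. \textbf{19} (1974), 549--577.
\bibitem{av} C. Apostol and D. Voiculescu, \textit{On a problem of Halmos}, Rev. Roumaine Math. Pures Appl. \textbf{19} (1974), 283--284.
\bibitem{ch} R.E. Curto and D.A. Herrero, \textit{On closures of joint similarity orbits}, Integral Equations Operator Theory \textbf{8} (1985), 489--556.
\bibitem{gerstenhaber} M. Gerstenhaber, \textit{On dominance and varieties of commuting matrices}, Ann. of Math. \textbf{73} (1961), 324--348.
\bibitem{hadwin} D.W. Hadwin, \textit{Nonseparable approximate equivalence}, Trans. Amer. Math. Soc. \textbf{266} (1981), 203--231.
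\bibitem{halmos} P.R. Halmos, \textit{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.
\bibitem{hartshorne} R. Hartshorne, \textit{Connectedness of the Hilbert scheme}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{29} (1966), 5--48.
\bibitem{normal} D.A. Herrero, \textit{Normal limits of nilpotent operators}, Indiana Univ. Math. J. \textbf{23} (1974), 1097--1108.
\bibitem{universal} D.A. Herrero, \textit{Almost every quasinilpotent Hilbert space operator is a universal quasinilpotent}, Proc. Amer. Math. Soc. \textbf{71} (1978), 212--216.
\bibitem{book} D.A. Herrero, \textit{Approximation of Hilbert Space Operators, Vol. I}, Research Notes in Math. 72, Pitman, Boston, 1982.
\bibitem{im} M. Izumi and M. Mori, \textit{Determination of the distance from a projection to nilpotents}, arXiv:2406.09234.
\bibitem{mt} T.S. Motzkin and O. Taussky, \textit{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. \textbf{80} (1955), 387--401.
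\bibitem{niemiec} P. Niemiec, \textit{Norm closures of orbits of bounded operators}, arXiv preprint, July 2011.
\bibitem{rota} G.-C. Rota, \textit{On models for linear operators}, Comm. Pure Appl. Math. \textbf{13} (1960), 469--472.
\bibitem{skoufranis} P. Skoufranis, \textit{Normal limits of nilpotents in $C^*$-algebras}, arXiv:1205.3537.
\bibitem{taylor1} J.L. Taylor, \textit{A joint spectrum for several commuting operators}, J. Funct. Anal. \textbf{6} (1970), 172--191.
\bibitem{taylor2} J.L. Taylor, \textit{The analytic-functional calculus for several commuting operators}, Acta Math. \textbf{125} (1970), 1--38.
\bibitem{vasilescu} F.-H. Vasilescu, \textit{A Martinelli type formula for the analytic functional calculus}, Rev. Roumaine Math. Pures Appl. \textbf{23} (1978), 1587--1605.
\bibitem{voiculescu} D. Voiculescu, \textit{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.
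\end{thebibliography}

\end{document}
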